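\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\G{{\mathbb G}}
\def\hh{\hat h}
\def\Preper{\mathrm{Preper}}
\def\osc{\operatorname{osc}}
\def\diam{\operatorname{diam}}
\def\Fix{\mathrm{Fix}}
\def\Mon{\mathrm{Mon}}
\def\pr{\mathrm{pr}}

\title{Effective uniformity for common preperiodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two rational maps of degrees at most $d$ either have the same preperiodic points or share at most $d^{C\log\log d}$ of them, where $C$ is an absolute constant. A bound depending only on $d$ was conjectured by DeMarco, Krieger and Ye and recently obtained by Ji--Yap and DeMarco--Mavraki, with no estimate on its size. We also prove an effective lower bound of the same quality for the Arakelov--Zhang pairing. The main new tools are the product formula for Lyapunov exponents, combined with wild ramification, and polynomial bounds for decompositions of iterates.
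\end{abstract}

\maketitle

\section{Introduction}

DeMarco, Krieger and Ye \cite{DKY1,DKY2} conjectured that two rational maps of degree $d$ with different sets of preperiodic points share at most $B(d)$ such points. This was proved for Latt\`es maps by Poineau \cite{Po}, along one-parameter families by Mavraki and Schmidt \cite{MS}, for general pairs by DeMarco and Mavraki \cite{DM1} and Gauthier \cite{G}, and for polynomials by Gong and Yap \cite{GY}. The full conjecture is now a theorem of Ji and Yap \cite{JY} and of DeMarco and Mavraki \cite{DM2}.

The last two proofs rely on limits along ultrafilters or on bigness over parameter spaces, and they do not estimate $B(d)$. In the other direction, Doyle and Hyde \cite{DoH} showed that $B(d)>d^2$ for infinitely many $d$. We prove here that the growth of $B(d)$ is at most almost polynomial.

We write $\Preper(f)\subset\P^1(\C)$ for the set of preperiodic points of $f$. A map is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm n}$ or to plus or minus a Chebyshev polynomial. Our main result is as follows.

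\begin{Theorem}\label{tm:main}
There is an absolute constant $C$ with the following property. For any $d\geq3$ and any complex rational maps $f,g$ of degrees between $2$ and $d$, either $\Preper(f)=\Preper(g)$, or
\[\#\,\Preper(f)\cap\Preper(g)\leq d^{\,C\log\log d}.\]
\end{Theorem}

When one of the maps is not exceptional, $C$ is effectively computable, and the proof uses none of the earlier uniformity or rigidity theorems. When both are exceptional, the question does not depend on the degrees and we quote \cite{JY} in degree $4$.

As in \cite{DKY1,DKY2,G}, the bound comes from a lower bound for the Arakelov--Zhang pairing $\langle f,g\rangle$. For maps over $\bar\Q$, let $h(f,g)$ be the infimum, over all simultaneous conjugates, of the sum of the Weil heights of their vectors of coefficients.

\begin{Theorem}\label{tm:gap}
There is an effective absolute constant $C$ with the following property. Let $d\geq3$ and let $f,g\in\bar\Q(z)$ have degrees between $2$ and $d$. Assume that $f$ is not exceptional and that $\Preper(f)\neq\Preper(g)$. Put $\varepsilon=d^{-C\log\log d}$. Then
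\[\langle f,g\rangle\geq\varepsilon\,(h(f,g)+1),\]
and at most $1/\varepsilon$ points $x\in\P^1(\bar\Q)$ satisfy $\hh_f(x)+\hh_g(x)\leq\varepsilon\,(h(f,g)+1)$.
\end{Theorem}

The proof has an algebraic part and an arithmetic part. Call an irreducible curve $V\subset\P^1\times\P^1$ \emph{balanced} if its two projections have the same degree, denoted by $\deg V$. Put $V_n=(f^n\times f^n)(V)$. Periodicity and preperiodicity of curves always refer to $f\times f$. The algebraic part is the following statement.

\begin{Theorem}\label{tm:alg}
There is an effective absolute constant $C$ such that, for any $d\geq3$ and any non-exceptional $f\in\C(z)$ of degree between $2$ and $d$, the following hold.
\begin{enumerate}
\item If $f^n\circ u=A\circ h$ for non-constant rational functions with $\C(u,h)=\C(z)$, then $\min(\deg u,\deg h)\leq d^C$.
\item The sum of the degrees of all periodic balanced curves is at most $d^C$.
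\item Let $V$ be balanced, with $\deg V\leq N$ and $\deg V_n\leq N$. If $(\deg f)^n\geq N^Cd^{\,C\log\log d}$, then $V$ is preperiodic.
\end{enumerate}
\end{Theorem}

The first item is a counterpart for rational maps of the results of Zieve and M\"uller \cite{ZM} on decompositions of iterates of polynomials. The second is a quantitative relative of Levin's finiteness theorem \cite{Le}. The idea of controlling such equations by the genus of a Galois closure is due to Pakovich, see e.g.\ \cite{Pa}. We make it polynomial by means of a product set inequality of Olson \cite{O}. The factor $\log\log d$ arises only in Proposition~\ref{prop:closure}, and we do not know whether it can be removed.

For the arithmetic part, assume that $\langle f,g\rangle$ is very small. By Theorem~\ref{tm:alg}, a component of $\{g^n(x)=g^n(y)\}$ which is not preperiodic has an image of large degree and small height. This image is nearly equidistributed. On the other hand, the archimedean Lyapunov exponents of $g$ are positive. By the product formula, either the critical points of $g$ have large height, or points in the same fibre of $g^n$ are congruent at places of wild ramification. Both phenomena persist under $f\times f$ and prevent equidistribution. The use of congruences recalls the toric estimates of Amoroso and David \cite{AD}.

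This argument fails when $g$ has large height and small Lyapunov exponents. In that case we show that many local equilibrium measures are nearly carried by a segment, and we conclude with Newton polygons. The first of these two steps is a quantitative form of part of a theorem of Favre and Rivera-Letelier \cite{FRL2} on maps with zero Lyapunov exponent. The same obstruction appears in \cite{JY}, where it is handled through McMullen's rigidity theorem.

\section{Preliminaries}

\subsection{Conventions}\label{sec:conv}
The letters $C$ and $c$ denote effective positive absolute constants, which may change from line to line. We may assume that $d$ exceeds any given absolute constant. Replacing $f$ and $g$ by iterates, we may also assume that
\[d_1:=\deg f\quad\text{and}\quad d_2:=\deg g\quad\text{lie in }[\sqrt d,d].\]
We put $n_0=\lceil\log\log d\rceil$. Until Section~\ref{sec:final}, the map $f$ is not exceptional.

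\subsection{Potentials and heights}
We refer to \cite{BR,FRL1} for this material. Assume that $f$ and $g$ are defined over a number field $\K$, which we enlarge when needed. After a simultaneous conjugacy, $0,1,\infty$ are preperiodic for $g$.

Sums $\sum_v$ over places carry the weights $[\K_v:\Q_v]/[\K:\Q]$. We put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise. At a finite place we work on the Berkovich line over a complete algebraically closed extension $\C_v$ with value group $\mathbb R_{>0}$. We often omit $v$ from the notation.

Let $[x,y]=|X\wedge Y|/(\|X\|\|Y\|)$ be the chordal distance, for the Euclidean norm if $\epsilon_v=1$ and the maximum norm otherwise. Let $\lambda_0$ be the spherical area or the Dirac mass at the Gauss point. A probability measure $\nu$ has potential $U_\nu(x)=\int\log[x,y]\,d\nu(y)$, with $\Delta U_\nu=\nu-\lambda_0$. For measures with continuous potentials, the energy
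\[\|\nu-\nu'\|^2=-\int(U_\nu-U_{\nu'})\,d(\nu-\nu')\]
is a positive quadratic form. For $0<s\leq1$ we set $\lambda_{z,s}=\lambda_0+\Delta\log\max([z,\cdot],s)$. This probability measure is carried by the closed disc of centre $z$ and radius $s$, and its potential is $\log\max([z,\cdot],s)-\epsilon_vs^2/2$.

If $\pi$ is a non-constant map from a smooth projective curve to $\P^1$, and $\varphi$ is a function on this curve whose Laplacian has total variation $|\Delta\varphi|$, integration by parts gives
\begin{equation}\label{eq:transfer}
\Big|\int\varphi\;\pi^*(\nu-\nu')\Big|\leq|\Delta\varphi|\cdot\osc(U_\nu-U_{\nu'}),
\end{equation}
where $\osc=\sup-\inf$.

Let $\mu_f$ be the equilibrium measure of $f$. Put
\[G_f=U_{\mu_f}-\tfrac12\int U_{\mu_f}d\mu_f,\qquad\Phi_f(x,y)=\log[x,y]-G_f(x)-G_f(y).\]
The function $\Phi_f$ does not depend on the coordinate, and $\int\Phi_f(x,y)\,d\mu_f(y)=0$. We have
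\begin{equation}\label{eq:Phi}
\sum_{f(z)=a}\Phi_f(z,y)=\Phi_f(a,f(y)),\qquad\sum_v\Phi_f(x,y)=-\hh_f(x)-\hh_f(y)\quad(x\neq y).
\end{equation}
Moreover $\hh_f=h+\sum_vG_f$, where $h$ is the height attached to our norms, and $2\langle f,g\rangle=\sum_v\|\mu_f-\mu_g\|^2$.

We measure the size of the pair $(f,g)$, and the distance between $f$ and $g$, by
\begin{gather*}
\Lambda_v=\osc G_f+\osc G_g+\epsilon_v,\qquad H=\sum_v\Lambda_v\geq1,\\
\omega_v=\osc(G_f-G_g),\qquad\omega=\sum_v\omega_v.
\end{gather*}
Since $U_\nu\leq0$ and $\int U_\nu\,d\lambda_0=-\epsilon_v/2$, we have $|G_f|,|G_g|\leq\Lambda_v$. The function $\hh_f-\hh_g$ has oscillation at most $\omega$. It is $\leq0$ on $\Preper(f)$ and $\geq0$ on $\Preper(g)$. Hence
\begin{equation}\label{eq:close}
|\hh_f-\hh_g|\leq\omega .
\end{equation}

\subsection{H\"older estimates and equidistribution}
We need the estimates of \cite{G} and \cite{FRL1} with their dependence on $d$. Fix an integer $k\geq1$ and put $r_v=r_v(k)=e^{-3dk\Lambda_v}$. The first two lemmas also hold with $g$ in place of $f$.

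\begin{lemma}\label{lm:holder}
If $[x,y]\leq r_v$, then $|G_f(x)-G_f(y)|\leq d^{-k/2}\Lambda_v$. Consequently
\[\int\log^+\frac{r_v}{[x,y]}\,d\mu_f(y)\leq2d^{-k/2}\Lambda_v\quad\text{for all }x.\]
\end{lemma}

\begin{proof}
We may assume $\Lambda_v>0$. Let $F$ be a homogeneous lift of $f$. On unit vectors, $\log\|F\|=d_1G_f-G_f\circ f+\mathrm{const}$, so $\log\|F\|$ has oscillation at most $2d\osc G_f$. By the Cauchy inequalities, $f$ and $\log\|F\|$ are $e^{2d\Lambda_v}$-Lipschitz. At a finite place, $\log\|F\|$ is moreover constant on discs of radius less than $e^{-2d\Lambda_v}$. Iterating the functional equation $k$ times, we get $|G_f(x)-G_f(y)|\leq d_1^{-k}\osc G_f+\epsilon_ve^{-dk}$. Finally, the integral equals $\int(G_f-G_f(x))\,d\lambda_{x,r_v}+\epsilon_vr_v^2/2$.
\end{proof}

For $r_v\leq s\leq1$, define the test function $\Psi_{z,s}=\log\max([z,\cdot],s)-G_f$. Up to a constant it equals $U_{\lambda_{z,s}}-U_{\mu_f}$, and $\|\lambda_{z,s}-\mu_f\|^2\leq Cdk\Lambda_v$.

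\begin{lemma}\label{lm:points}
Let $E\subset\P^1(\bar\Q)$ be a Galois-invariant set of $N$ points, with mean height $\hh_f(E)\leq\eta H$. Let $\nu_v$ be the mean of the measures $\lambda_{y,r_v^2}$, $y\in E$, and put $\mathcal E=\eta+dk/N+d^{-k/2}$. Then
\[\sum_v\|\nu_v-\mu_f\|^2\leq C\mathcal EH,\qquad
\sum_v\sup_{z,s}\Big|\frac1N\sum_{y\in E}\Psi_{z,s}(y)-\int\Psi_{z,s}\,d\mu_f\Big|\leq C\sqrt{dk\mathcal E}\,H.\]
\end{lemma}

\begin{proof}
We have $\|\nu_v-\mu_f\|^2=\int(2G_f-U_{\nu_v})\,d\nu_v$. By Lemma~\ref{lm:holder}, this is at most
\[-N^{-2}\sum_{x\neq y\in E}\Phi_f(x,y)+C(dk/N+d^{-k/2})\Lambda_v .\]
Summing over $v$ and using \eqref{eq:Phi} gives the first bound. Replacing the mean of $\Psi_{z,s}$ over $E$ by $\int\Psi_{z,s}d\nu_v$ costs at most $Cd^{-k/2}\Lambda_v$. The second bound now follows from the Cauchy--Schwarz inequality, first for the energy and then for the sum over $v$.
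\end{proof}

Similarly, integrating $G_f-G_g$ against $\lambda_{x,r_v}-\lambda_{y,r_v}$ gives
\begin{equation}\label{eq:omega}
\omega\leq C\sqrt{dkH\langle f,g\rangle}+4d^{-k/2}H .
\end{equation}

\begin{lemma}\label{lm:curves}
Let $Z$ be a balanced curve of degree $N$ over $\K$, and put $\mu_Z=\pr_1^*\mu_f/N$. Assume that $\hh_f(y)\leq\eta H$ whenever $(x,y)\in Z$ and $\hh_f(x)=0$. For $v$ in a finite set, let $K_v$ be a continuous function on $(\P^1\times\P^1)^{\mathrm{an}}$. Assume that for each $x\in\P^1(\C_v)$, up to an additive constant, $K_v(x,\cdot)$ is within $e_v$ of a test function or of a difference of two test functions. Then, with $\mathcal E$ as above,
\[\sum_v\Big|\int K_v\,d\mu_Z-\iint K_v\,d\mu_f\,d\mu_f\Big|\leq C\sqrt{dk\mathcal E}\,H+2\sum_ve_v.\]
\end{lemma}

\begin{proof}
For all but finitely many $a\in\Preper(f)$, the fibre of $Z$ over $a$ has $N$ points. Apply Lemma~\ref{lm:points} to this fibre over the field $\K(a)$. Then let $a$ run through a sequence of distinct preperiodic points, whose Galois orbits equidistribute to $\mu_f$ at every place.
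\end{proof}

\subsection{Lyapunov exponents and wild ramification}
Let $g^\#$ be the chordal derivative and $L_v=\int\log g^\#d\mu_g$. Comparing Laplacians and means, we find
\begin{equation}\label{eq:derivative}
\lim_{z'\to z}\big(\Phi_g(g(z),g(z'))-\Phi_g(z,z')\big)=L_v+\sum_{\xi}\Phi_g(z,\xi),
\end{equation}
where $\xi$ runs over the critical points of $g$ with multiplicity. Summing over $v$ at a non-critical preperiodic point gives the product formula
\begin{equation}\label{eq:crit}
\sum_vL_v=h_{\mathrm{crit}}:=\sum_\xi\hh_g(\xi).
\end{equation}
At archimedean places $L_v\geq\frac12\log d_2$, see e.g.\ \cite{BD}.

Now let $v$ be finite, let $A$ be a non-constant rational function, and let $\zeta$ be a point of type II, of chordal diameter $\diam\zeta$. Put
\[\delta_A(\zeta)=\log\frac{\diam A(\zeta)}{A^\#(\zeta)\,\diam\zeta}.\]
This quantity does not depend on coordinates, and $\delta_{A\circ A'}=\delta_A\circ A'+\delta_{A'}$. Write $\Mon(A)$ for the monodromy group of $A$. Set $\nu_i=d_2^{-i}(g^i)^*\lambda_0$ and $\bar\nu_p=(\nu_1+\dots+\nu_p)/p$. The potentials of $\bar\nu_p$ converge uniformly to that of $\mu_g$.

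\begin{lemma}\label{lm:different}
For all but finitely many open discs with boundary $\zeta$, and any $x$ in such a disc,
\begin{equation}\label{eq:different}
\delta_A(\zeta)=\sum_{A(x')=A(x),\ x'\neq x}\log^+\frac{\diam\zeta}{[x,x']}.
\end{equation}
Moreover $0\leq\delta_A\leq-\log|\#\Mon(A)|_v$, and $\liminf_p\int\delta_g\circ g^i\,d\bar\nu_p\geq-L_v$ for every $i\geq0$. In particular $L_v\geq\log|d_2!|_v$.
\end{lemma}

\begin{proof}
For the first two assertions, we may assume that $\zeta$ and $A(\zeta)$ are the Gauss point. On a general residue disc, $A$ has Weierstrass degree equal to the inseparable degree $q$ of its reduction, and $|A'(x)|=|A'|(\zeta)$. Weierstrass preparation gives \eqref{eq:different}. The coefficient of order $q$ is a unit, so $|A'|(\zeta)\geq|q|_v$. The integer $q$ divides the local degree of $A$ at $\zeta$. The latter is the size of an orbit of a decomposition group, so it divides $\#\Mon(A)$.

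As $g_*\nu_i=\nu_{i-1}$, the diameters telescope and $\int\delta_g\,d\bar\nu_p\geq-\int\log g^\#d\bar\nu_p$. The right side tends to $-L_v$ by \eqref{eq:transfer}. Since $\delta_g$ is bounded, composing it with $g^i$ does not change the lower limit.
\end{proof}

\section{Decompositions of iterates and preperiodic curves}

In this section we work over $\C$. Let $\Omega$ be an algebraic closure of $\C(x)$. A \emph{field} means a subfield of $\Omega$ which is the function field of a curve. For $z\in\Omega$ we write $z_i=f^i(z)$.

\subsection{A genus bound for Galois closures}
An extension $X/X'$ is \emph{elementary} if its Galois closure $\tilde X$ has genus at most $1$. Let $\mathcal G$ be its Galois group. The classification of finite groups acting on such curves gives the following facts.
\begin{itemize}
\item[(E1)] Either $\#\mathcal G\leq60$, or $\tilde X=\C(\G)$, where $\G$ is $\G_m$ or an elliptic curve, and the translations in $\mathcal G$ form a normal subgroup of index at most $6$.
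\item[(E2)] In genus $0$ we have $[\tilde X:X]\leq60$. In genus $1$ all inertia groups have order at most $6$.
\item[(E3)] A non-trivial element of an inertia group fixes at most $60$ sheets of $X/X'$.
\end{itemize}
For (E3), note that the number of fixed sheets is at most the order of the centralizer. This order is at most $24$ in genus $1$. In a cyclic or dihedral group, only a non-central reflection can fix a sheet, and its centralizer has order at most $4$.

\begin{lemma}\label{lm:olson}
Let $T=XT'$ be a compositum of genus at most $1$, with $X':=X\cap T'\neq\C$. Put $k=[T:T']$. If $k>252$ and $[T:X]\geq2k^2$, then $X/X'$ is elementary.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the group of a Galois closure of $T/X'$. The subgroups $U,U'$ fixing $X,T'$ generate $\mathcal G$. Put $N=[X:X']$ and $m=[T:X]$. To a coset $o=\gamma U'$ attach the $k$-element subset $O_o=\gamma U'U/U$ of $\mathcal G/U$. The sheets of $T/X'$ are the pairs $(y,o)$ with $y\in O_o$, and each $y$ belongs to $m$ pairs.

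For a point $b$ of the curve of $X'$, let $\mathbb E_b$ denote the mean over the elements $\tau$ of an inertia group at $b$. Let $\Fix(\tau)\subset\mathcal G/U$ be the fixed set of $\tau$. By Burnside's lemma, the ramification divisor of $T/X$ has degree $\sum_b\mathbb E_b\#\{(y,o):\tau y=y,\ \tau o\neq o\}$. This is at most $2m$ by Riemann--Hurwitz. In the same way, $\sum_b\mathbb E_b\#\{(y,o):\tau y\neq y,\ \tau o=o\}\leq2k$.

Let $\partial(\tau)$ be the number of pairs $(y,o)$ with $y\in\Fix(\tau)$ and $O_o\not\subset\Fix(\tau)$. Separating the cases $\tau o\neq o$ and $\tau o=o$, we get
\[\sum_b\mathbb E_b\,\partial(\tau)\leq2m+2k^2\leq3m .\]
On the other hand $\partial(\tau)=m(\#\Fix(\tau)-\#\mathcal A/\#U)$, where $\mathcal A=\{\gamma:\gamma U'U/U\subset\Fix(\tau)\}$. Olson's theorem \cite{O} states that non-empty finite subsets of a group satisfy $\#\mathcal A\mathcal B\geq\#\mathcal A+\frac12\#\mathcal B$, unless $\mathcal A\mathcal B\mathcal B^{-1}\mathcal B=\mathcal A\mathcal B$. Take $\mathcal B=U'U$, for which the exception means $\mathcal A\mathcal B=\mathcal G$. If $\tau$ acts non-trivially on $\mathcal G/U$, we obtain
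\[\partial(\tau)\geq m\min(\#\Fix(\tau),k/2)\geq\frac{mk}{2N}\,\#\Fix(\tau).\]
So these elements $\tau$ contribute at most $6N/k$ to $\sum_b\mathbb E_b\#\Fix(\tau)$.

Let $e_b$ be the ramification index of $\tilde X/X'$ at $b$, and let $p_{X'}$ be the genus of $X'$. Since $X$ has genus at most $1$, we have $N(2p_{X'}-2)+\sum_b\mathbb E_b(N-\#\Fix(\tau))\leq0$. Therefore
\[2p_{X'}-2+\sum_b(1-1/e_b)\leq6/k<1/42 .\]
By Hurwitz's bound the left side is $\leq0$, so $\tilde X$ has genus at most $1$.
\end{proof}

\subsection{Symmetries of iterates}
We recognize exceptional maps by means of meromorphic sections of the twelfth power of the canonical bundle, which we call $12$-differentials.

\begin{lemma}\label{lm:diff}
There is no $12$-differential $\alpha$ on $\P^1$, with poles of order at most $12$, such that $\alpha$, $f^*\alpha$ and $(f^2)^*\alpha$ have no zeros.
\end{lemma}

\begin{proof}
Put $a=12+\operatorname{ord}\alpha$ and $a'=12+\operatorname{ord}f^*\alpha$. These functions take values in $\{0,\dots,12\}$ and satisfy $a'(y)=\deg_y(f)\,a(f(y))$. Also $a'=12$ outside at most $24$ points. If $z$ has more than $24$ preimages, then $12/a(z)$ is the largest local degree above $z$. Otherwise some local degree exceeds $12$, and $a(z)=0$.

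Thus $f$ determines the divisor of $\alpha$, and in the same way that of $f^*\alpha$. Hence $a=a'$, and $f$ is a self-covering of the parabolic orbifold with weights $12/a$. Such a map is exceptional \cite[\S9]{DH}.
\end{proof}

\begin{lemma}\label{lm:right}
Let $\G$ be $\G_m$ or an elliptic curve. Let $\pi$ be a non-constant rational function on $\G$ of degree at most $P$, where $P\geq d$. If $f^n\circ\pi$ is invariant under a finite subgroup $\Gamma\subset\G$ for some $n$, then $\#\Gamma\leq P^{28}$.
\end{lemma}

\begin{proof}
Assume that $\#\Gamma>P^{28}$, and put $\pi_i=f^i\circ\pi$. We claim that every component $V$ of $\{\pi_2(s)=\pi_2(t)\}\subset\G^2$ is a coset of an algebraic subgroup. If $V$ is not a coset, its stabilizer has order at most $2P^6$. Indeed, it acts freely on a non-empty finite intersection $V\cap(V+t)$, and $\deg V\leq P^3$.

Let $l$ be minimal with $d_1^l\geq P^7$, so that $P^7\leq\deg\pi_l\leq P^9$. Let $\Gamma_1\subset\Gamma$ be the subgroup preserving $\pi_l$. The field $T=\C(\G/\Gamma_1)$ is the compositum of $X=\C(\G/\Gamma)$ and $T'=\C(\pi_l)$, and $X'=X\cap T'$ contains $\pi_{n+l}$. With $k=[T:T']\leq P^9$, we have $[T:X]\geq P^{19}\geq2k^2$.

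If $k\leq252$, then $\#\Gamma_1\geq P^7/252$ and the image of $V$ in $(\G/\Gamma_1)^2$ has degree at most $252$. The stabilizer of $V$ in $\Gamma_1^2$ then has order at least $\#\Gamma_1/252>2P^6$, so $V$ is a coset.

If $k>252$, then $X/X'$ is elementary by Lemma~\ref{lm:olson}, and the image of $V$ in $(\G/\Gamma)^2$ is a component of the fibre product over $X'$. When $\G$ is elliptic, these components are images of graphs of automorphisms of an isogenous curve, so $V$ is a coset.

When $\G=\G_m$, we first show that $\tilde X$ has genus $0$. Otherwise, by (E2), the ramification indices of $T/X'$ are at most $6$ outside $\{0,\infty\}$, and they exceed $6k$ at $0$ and $\infty$. The fibre of $T/T'$ through $0$ is then contained in $\{0,\infty\}$. But the indices of $T/T'$ are at most $6$, as it is a base change of $X/X'$. This would give $k\leq12$. So the genus is $0$, and by (E2) the image of $V$ has degree at most $60$. The stabilizer of $V$ has order at least $\#\Gamma/60$, and the claim follows.

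Let $\beta$ be a non-zero invariant form on $\G$. On each $V$, the ratio $\pr_2^*\beta/\pr_1^*\beta$ is a constant in $\mathrm{End}(\G)\otimes\Q$. These constants form a finite set closed under multiplication, so they are twelfth roots of unity. Hence $\beta^{12}=\pi_2^*\alpha$ for a $12$-differential $\alpha$ on $\P^1$. This $\alpha$ contradicts Lemma~\ref{lm:diff}.
\end{proof}

We now set $M=d^{61}$. The next statement contains item (1) of Theorem~\ref{tm:alg}.

\begin{proposition}\label{prop:square}
Let $t\in\Omega\setminus\C$ and let $K$ be a field containing $t_n$ for some $n$. If $K(t)$ has genus at most $1$, then
\[\min\big([K(t):K],\,[K(t):\C(t)]\big)\leq M .\]
\end{proposition}

\begin{proof}
Assume that both degrees exceed $M$. As $[K(t_i):K(t_{i+1})]\leq d$, there is $i$ with $d^{29}<[K(t):K(t_i)]\leq d^{30}$. Apply Lemma~\ref{lm:olson} to $X=\C(t)$ and $T'=K(t_i)$. We get an elementary extension $\C(t)/X'$ of degree greater than $d^{29}$, with $t_i\in X'$.

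Take $\G$ as in (E1), and divide it by the translations fixing $t$. Then $t$ becomes a function of degree at most $6$, and $t_i$ is invariant under at least $d^{29}/6$ translations. This contradicts Lemma~\ref{lm:right}.
\end{proof}

\begin{lemma}\label{lm:left}
Let $L/\C(t_l)$ be a Galois extension. If $L(t)/\C(t)$ has at most $d_1^{l-3}$ branch points, then $[L:\C(t_l)]\leq d^4$.
\end{lemma}

\begin{proof}
Let $e(y)$ be the ramification index of $L$ over $y$. Outside at most $d_1^{l-3}$ points $z$, the local degree of $f^l$ at $z$ is divisible by $e(f^l(z))$. Riemann--Hurwitz for $f^l$ gives $\sum(1-1/e(y))\leq2+d_1^{-3}$. So $L$ has genus at most $1$.

Assume that the degree exceeds $d^4$. Then $L$ has genus $1$, or the extension is cyclic or dihedral of genus $0$. In each case there is a $12$-differential $\alpha$ without zeros, with a pole of order $12(1-1/e(y))$ where $e(y)\leq6$, and of order $12$ at the at most two points where $e(y)>d^4/2$.

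The pullback $(f^l)^*\alpha$ has at most $d_1^{l-3}+4d_1^l/d^4$ poles, of order at most $12$. Its divisor of zeros therefore has degree less than $d_1^{l-2}$. It follows that $f^*\alpha$ and $(f^2)^*\alpha$ have no zeros, contrary to Lemma~\ref{lm:diff}.
\end{proof}

\begin{lemma}\label{lm:compositum}
There is an absolute constant $l_0$ with the following property. For $j\geq l_0$, consider the fields $X\ni x_j$ such that $[X:\C(x_j)]\leq M^2$ and $X(x_{j-l_0})$ has genus at most $1$. Their compositum has degree at most $d^C$ over $\C(x_j)$.
\end{lemma}

\begin{proof}
Fix an absolute constant $l$ with $d_1^l\geq d^4M^6$, and let $l_0=255l$. For $s\leq255$, put $Y_s=\C(x_{j-sl})$ and $k_s=[XY_s:Y_s]$. The sequence $k_s$ is non-increasing, and $XY_s/Y_s$ has at most $2M^2$ branch points. We claim that, for some $s\leq254$, the field $X$ lies in a Galois extension $L/Y_s$ such that $LY_{s+1}/Y_{s+1}$ has at most $2M^2$ branch points.

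If $k_2\leq252$, choose $s$ with $k_s=k_{s+1}$ and let $L$ be the Galois closure of $XY_s/Y_s$. Then $LY_{s+1}$ is the Galois closure of $XY_{s+1}/Y_{s+1}$, so it has the same branch points.

If $k_2>252$, then $X/(X\cap Y_1)$ is elementary by Lemma~\ref{lm:olson}. Take $s=1$ and $L=\tilde XY_1$. By (E3), a non-trivial inertia element of $LY_2/Y_2$ cannot fix all $k_2$ sheets of $XY_2/Y_2$. So these two extensions have the same branch points, which proves the claim.

Fix $s$. By Lemma~\ref{lm:left}, any compositum of at most $4\log_2d+1$ of the corresponding fields $L$ has degree at most $d^4$ over $Y_s$. Each strict enlargement at least doubles the degree, so the same bound holds for the compositum of all of them. It remains to take the compositum over $s$.
\end{proof}

\subsection{Curves with small images: proof of Theorem~\ref{tm:alg}}

\begin{lemma}\label{lm:gap}
Let $V$ be balanced, let $N\geq M^2$, and let $d_1^l\geq N^5$. If $\deg V_a\leq N$ and $\deg V_b\leq N$, then for $a+l\leq i\leq b-l$ the curve $V_i$ has geometric genus at most $1$ and degree at most $M^2$.
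\end{lemma}

\begin{proof}
Let $(x,y)$ be a generic point of $V$ and put $K_i=\C(x_i,y_i)$. Note that $\deg V_{i-1}\leq d_1\deg V_i$. Let $i_0\geq b-l$ be maximal with $d_1^{b-i_0}>NM$. Then $\deg V_{i_0}\leq dN^2M\leq N^3$. By descending induction, it suffices to prove the conclusion for $a+l\leq i\leq i_0$ under the assumption $\deg V_i\leq N^3$.

We have $[K_a:K_i]\geq d_1^l/N^3\geq N^2$, and $K_a$ has genus less than $N^2$. So $K_i$ has genus at most $1$. Since $[K_b(x_i):K_b]\geq d_1^{b-i}/N>M$, Proposition~\ref{prop:square} gives $[K_b(x_i):\C(x_i)]\leq M$. Apply it again with $K=K_b(x_i)$ and $t=y_i$. As $[K_i:K]\leq\deg V_i=[K_i:\C(y_i)]$, we get $[K_i:K]\leq M$. Hence $\deg V_i\leq M^2$.
\end{proof}

In particular, a periodic balanced curve has degree at most $M^2$.

Call $\sigma\in\mathrm{Aut}(\Omega/\C)$ \emph{balanced} if the curve with generic point $(x,\sigma x)$ is balanced. Such automorphisms form a group. The degrees $D_i(\sigma)=[\C(x_i,\sigma x_i):\C(x_i)]$ satisfy $D_i(\sigma^{-1})=D_i(\sigma)$ and $D_i(\sigma\sigma')\leq D_i(\sigma)D_i(\sigma')$.

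\begin{proposition}\label{prop:closure}
Let $j\geq Cn_0$. Let $\mathcal S$ be a set of balanced automorphisms such that $D_i(\sigma)\leq M^2$ for $\sigma\in\mathcal S$ and $0\leq i\leq2j$. Then the orbit of $x_j$ under the group $\langle\mathcal S\rangle$ generates a field of genus $0$, on which $\langle\mathcal S\rangle$ acts through a group of order at most $d^C$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lm:gap} repeatedly with $N=M^4$. By induction on $s\geq1$, if $w$ is a word of length at most $2^s$ in $\mathcal S^{\pm1}$ and $Cs\leq i\leq2j-Cs$, then $D_i(w)\leq M^2$ and $\C(x_i,wx_i)$ has genus at most $1$.

Let $l$ be a large absolute constant and let $i\in\{j-2l,j-l,j\}$. Consider the increasing sequence of fields generated by the $wx_i$ with $w$ of length at most $0,1,\dots,2^s$. By Lemma~\ref{lm:compositum}, their degrees over $\C(x_i)$ are at most $d^C$. We can take $s=O(n_0)$ with $2^s>\log_2(d^C)$. Then two consecutive fields are equal, so they equal the field $\mathcal F_i$ generated by the whole orbit of $x_i$.

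The field $\mathcal F_i$ is a compositum of at most $C\log d$ extensions of $\C(x_i)$ with at most $2M^2$ branch points each. So its genus is at most $d^C$. Moreover $[\mathcal F_{i-l}:\mathcal F_i]\geq d_1^l/d^C$ for $i=j-l$ and $i=j$. These constants do not depend on $l$. For $l$ large, it follows that $\mathcal F_{j-l}$ and $\mathcal F_j$ have genus at most $1$.

Suppose that $\mathcal F_j$ has genus $1$, or that $\mathcal F_{j-l}/\mathcal F_j$ has at most two branch points. Then this extension is the quotient of an elliptic curve or of $\G_m$ by a finite subgroup. For $l$ large this contradicts Lemma~\ref{lm:right}, applied to $\pi=x_{j-l}$. So $\mathcal F_j$ has genus $0$, and the number of branch points lies between $3$ and $d^C$. The group $\langle\mathcal S\rangle$ permutes them, and a M\"obius map is determined by its values at three points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:alg}]
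Item (1) follows from Proposition~\ref{prop:square}. For (2), let $\mathcal S$ be the set of all $\sigma$ such that $(x,\sigma x)$ lies on a periodic balanced curve. Each such curve has a generic point $(x_j,\sigma x_j)$ with $\sigma\in\mathcal S$. By Proposition~\ref{prop:closure} there are at most $d^C$ of them, each of degree at most $M^2$.

We turn to (3). Take $j=O(n_0)$ as in Proposition~\ref{prop:closure}. By Lemma~\ref{lm:gap}, after replacing $V$ by one of its images, we have $\deg V_i\leq M^2$ for $0\leq i\leq2j+6$. Choose $\sigma,\phi\in\mathrm{Aut}(\Omega/\C)$ with $(x,\sigma x)\in V$ and $\phi x=x_1$. For an automorphism $w$, put $w'=\phi^{-1}w\phi$, and let $V(w)$ be the curve with generic point $(x_j,wx_j)$. Then $(f\times f)(V(w))=V(w')$.

Set $\sigma_0=\sigma$ and $\sigma_{a+1}=\sigma_a'$. Proposition~\ref{prop:closure} applies to $\{\sigma_0,\dots,\sigma_6\}$ and yields a finite group $\Sigma\subset\mathrm{PGL}_2(\C)$. Let $\Sigma_a$ be the subgroup generated by the images of $\sigma_0,\dots,\sigma_a$. If $\Sigma_a=\Sigma_{a+1}$, the curves $V(w)$ with $w\in\langle\sigma_0,\dots,\sigma_a\rangle$ form a finite set. This set is stable under $f\times f$ and contains $V_j$, and we are done.

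So assume that $\Sigma_0\subsetneq\dots\subsetneq\Sigma_6=\Sigma$. Then $\#\Sigma\geq64$, so $\Sigma$ is cyclic or dihedral. Its cyclic subgroup $R$ of rotations acts freely on the orbit of $x_j$, because every subgroup of $R$ is normal in $\Sigma$. If $w^p$ fixes $x_j$, then it fixes $x_{j+1}$, and so $(w')^p$ fixes $x_j$. This has two consequences for $w\in\langle\sigma_0,\dots,\sigma_5\rangle$:
\begin{itemize}
\item if $w'$ acts as a rotation of order greater than $2$, then $w$ acts as a rotation;
\item if both act as rotations, then $w'$ acts as a power of $w$.
\end{itemize}
In particular, two consecutive $\sigma_a$ are never both rotations. Let $R_0\subset R$ be generated by $R\cap\Sigma_2$ and by the element of order $2$ of $R$, if there is one. By induction on $a$, every rotation coming from $\langle\sigma_a,\sigma_{a+1},\sigma_{a+2}\rangle$ lies in $R_0$. One of $\sigma_a,\sigma_{a+1}$ is a reflection, so the image of $\sigma_{a+2}$ lies in $R_0\Sigma_{a+1}$. Hence $\Sigma=R_0\Sigma_2$ and $[\Sigma:\Sigma_2]\leq2$, a contradiction.
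\end{proof}

\subsection{A criterion for equality of preperiodic sets}
Let $S$ be the balanced curve parametrized by $(f\circ g,\,g\circ f)$. Its degree is at most $d^2$.

\begin{lemma}\label{lm:S}
If $S$ is preperiodic, then $\Preper(f)=\Preper(g)$.
\end{lemma}

\begin{proof}
We use canonical heights attached to a Moriwaki height with the Northcott property \cite{Mo}, over a finitely generated field of definition. The curves $S_i$ are finite in number, rational and balanced. So $\hh_f\circ\pr_1-\hh_f\circ\pr_2$ is bounded on their union. It is multiplied by $d_1$ under $f\times f$, so it vanishes there. Thus $\hh_f\circ g\circ f=d_1\hh_f\circ g$. The bounded function $\hh_f\circ g-d_2\hh_f$ is therefore multiplied by $d_1$ under $f$, and it vanishes too. Hence $\hh_f=\hh_g$.
\end{proof}

Call a component $V$ of $W_n=\{g^n(x)=g^n(y)\}$ \emph{good} if $V$ and $(g\times g)(V)$ are both preperiodic, and \emph{bad} otherwise. The components of a composition of two preperiodic correspondences are preperiodic. So the good components define an equivalence relation. By L\"uroth's theorem there is a decomposition
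\[g^n=A_n\circ B_n\]
such that they are exactly the components of $\{B_n(x)=B_n(y)\}$.

\begin{lemma}\label{lm:factor}
There is an integer $a_0=O(n_0)$ such that, if $\deg B_n\geq d^{a_0}$ for some $n$, then $S$ is preperiodic.
\end{lemma}

\begin{proof}
Put $y=g(x)$. For $p$ large, item (2) of Theorem~\ref{tm:alg} shows that $x_p$ and $y_p$ have at most $d^C$ conjugates over $\C(B_n(x))$. So $K=\C(B_n(x),x_p,y_p)$ has index $\iota\geq d^{a_0-C}$ in $\C(x)$.

Let $i$ be maximal with $d_2d_1^i\leq\iota$. For $t\in\{x_{i-1},x_i,y_{i-1},y_i\}$, the index of $\C(t)$ in $\C(x)$ lies between $\iota/d^3$ and $\iota$. Proposition~\ref{prop:square} gives $[K(t):\C(t)]\leq M$ and $[K(t):K]\leq d^3M$. So each of these four elements has degree at most $d^3M^2$ over the field generated by any other.

Substituting $f(x)$ for $x$, we see that $f^{i-1}gf(x)$ has degree at most $d^3M^2$ over $\C(x_i)$. It thus has degree at most $d^6M^4$ over $\C(y_i)$. This means that $\deg S_{i-1}\leq d^6M^4$, and item (3) of Theorem~\ref{tm:alg} applies.
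\end{proof}

\section{Ramification and a height inequality on curves}

In this section and the next, $f$ and $g$ are defined over a number field.

\subsection{An inequality for bad components}

\begin{proposition}\label{prop:bad}
Let $k\geq n\geq n_0$, and assume that $\omega\leq d^{-Ck}H$.
\begin{enumerate}
\item If $(z,z)$ lies on a bad component of $W_n$, then $\hh_g(z)\leq d^{-k}H$.
\item We have $\displaystyle\sum_{v\text{ finite}}\limsup_{p\to\infty}\int\delta_{A_n}\circ B_n\,d\bar\nu_p\leq d^{-k}H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V$ be a bad component. By item (3) of Theorem~\ref{tm:alg}, there are $j=O(k)$ and $F\in\{f^j,f^j\circ g\}$ such that $Z=(F\times F)(V)$ has degree at least $d^{6k}$. The two coordinates of a point of $V$ have the same height $\hh_g$. By \eqref{eq:close}, the two coordinates of a point of $Z$ have the same height $\hh_f$ up to $C\omega\deg F$.

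Put $r_v=r_v(10k)$ and $Y=f^{-10k}\{0,\infty\}$. Let $\rho(x)=r_v$ at archimedean places and $\rho(x)=\max(r_v,\min_{y\in Y}[x,y])$ at finite places. Define
\[\kappa_v(x,y)=\log^+\frac{\rho(x)}{[x,y]},\qquad K_v(x,y)=\Phi_f(x,y)+\kappa_v(x,y)=\Psi_{x,\rho(x)}(y)-G_f(x).\]
We have $K_v=0$ if $\Lambda_v=0$. At a finite place, consider an open chordal disc avoiding $Y$. Both coordinates of a lift of $f^{10k}$ have constant absolute value on unit vectors above this disc. So $G_f$ varies by at most $d^{-5k}\Lambda_v$ on it. Together with Lemma~\ref{lm:holder}, this gives at every place
\[\int K_v(x,y)\,d\mu_f(y)=\int(G_f-G_f(x))\,d\lambda_{x,\rho(x)}+\epsilon_vr_v^2/2\leq2d^{-5k}\Lambda_v .\]
By Lemma~\ref{lm:curves} with parameter $10k$, we obtain $\sum_v\int K_v\,d\mu_Z\leq\frac13d^{-2k}H$.

We work on the normalization of $V$, and put $\mu_V=\pr_1^*\mu_g/\deg V$. The measure $\mu_Z$ is the image of the analogous measure built from $F^*\mu_f/\deg F$. The potentials of $F^*\mu_f/\deg F$ and $\mu_g$ differ by a function of oscillation at most $\omega_v$. We have
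\[\min_{y\in Y}[x,y]=\prod_{y\in Y}[x,y]\Big/\max_{y\in Y}\prod_{y'\neq y}[x,y'],\]
so $K_v(Fx,Fy)$ is a difference of quasi-subharmonic functions on $V$, with Laplacian of total variation at most $C\,\#Y\deg F\deg V$. By \eqref{eq:transfer} and the assumption on $\omega$,
\begin{equation}\label{eq:Ksmall}
\sum_v\int K_v(Fx,Fy)\,d\mu_V\leq\tfrac23d^{-2k}H .
\end{equation}

Let $\bar L_f,\bar L_g$ be the canonical adelic line bundles. The equation $F(x)=F(y)$ defines a non-zero section $s$ of $\bar N=(F\pr_1)^*\bar L_f+(F\pr_2)^*\bar L_f$ on $V$, with $\log\|s\|=\Phi_f(Fx,Fy)$. Since $g^n\pr_1=g^n\pr_2$ on $V$, the bundles $\pr_1^*\bar L_g$ and $\pr_2^*\bar L_g$ agree up to torsion. Normalized intersection numbers thus satisfy
\[\bar N\cdot\pr_1^*\bar L_g=2\deg V\,(F^*\bar L_f\cdot\bar L_g)\leq2\omega\deg F\deg V .\]
Here we used \eqref{eq:close} and the fact that $F^*\bar L_f\cdot\bar L_g$ is the limit of $\hh_f\circ F$ along any sequence of distinct points of $\Preper(g)$. Computing the same number with the section $s$ and using \eqref{eq:Ksmall}, we get
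\begin{equation}\label{eq:attraction}
\frac{\hh_g(\pr_{1*}\operatorname{div}s)}{\deg V}+\sum_v\int\kappa_v(Fx,Fy)\,d\mu_V\leq d^{-2k}H,
\end{equation}
where the height of a divisor is the sum of the heights of its points. All terms are non-negative and $\deg V\leq d^k$. This proves (1).

For (2), let $v$ be finite and let $x$ lie in a general open disc with boundary a type II point $\zeta$. By \eqref{eq:different},
\[\delta_{A_n}(B_n\zeta)=\delta_{g^n}(\zeta)-\delta_{B_n}(\zeta)=\sum_{V\text{ bad}}\ \sum_{(x,x')\in V}\log^+\frac{\diam\zeta}{[x,x']}.\]
The map $F$ attached to $V$ sends this disc onto an open disc of radius $\diam F(\zeta)$ which avoids $Y$. So $\rho(Fx)\geq\diam F(\zeta)$, and by the Schwarz lemma each term is at most $\kappa_v(Fx,Fx')$. Hence
\[\int\delta_{A_n}\circ B_n\,d\bar\nu_p\leq\sum_{V\text{ bad}}\int_V\kappa_v(Fx,Fy)\;\pr_1^*\bar\nu_p .\]
Let $p\to\infty$ using \eqref{eq:transfer}, and sum over $v$. We conclude by \eqref{eq:attraction}, since $\sum_V\deg V\leq d^k$.
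\end{proof}

\subsection{Large critical height or small total height}

\begin{proposition}\label{prop:first}
Let $m\geq n_0$ and assume that $\omega\leq d^{-Cm}H$. If $h_{\mathrm{crit}}\geq d^{-2m}H$ or $H\leq d^m$, then $S$ is preperiodic.
\end{proposition}

\begin{proof}
We may assume $a_0\geq n_0$. Let $l$ be a large absolute multiple of $a_0$, and put $n=2l$ and $k=2m+2n$. Proposition~\ref{prop:bad} applies. By Lemma~\ref{lm:factor}, it suffices to show that $\deg B_n\geq d^{a_0}$.

Assume first that $h_{\mathrm{crit}}\geq d^{-2m}H$. Let $\xi$ be a critical point of $g$ of maximal height. Each $z\in g^{-(n-1)}(\xi)$ has $\hh_g(z)>d^{-k}H$. It is critical for $g^n$, so $(z,z)$ lies on a component of $W_n$ other than the diagonal. This component is good, so $z$ is critical for $B_n$.

Since $\xi$ is not periodic, Riemann--Hurwitz shows that $g^{-3}(\xi)$ has at least three points. It also shows that three points have at least $d_2^i$ preimages under $g^i$. Hence $2\deg B_n\geq d_2^{n-4}$, which is enough.

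We may now assume that $H\leq d^m$ and $h_{\mathrm{crit}}\leq1$. Suppose that $\deg B_n<d^{a_0}$. Write $g^l=u\circ b$ and $B_n=h\circ b$ with $\C(u,h)=\C(z)$. Then $g^l\circ u=A_n\circ h$, and $\deg u\geq d_2^l/d^{a_0}\geq2(\deg h)^2$.

If $\deg h>252$, Lemma~\ref{lm:olson} shows that $\Mon(h)$ is a subquotient of the group of an elementary extension. By (E1) it has an abelian normal subgroup of index at most $60$. This subgroup has at most $60$ orbits and acts on each through a regular quotient. So in every case
\[\log\#\Mon(h)\leq C+60\log\deg h\leq Ca_0\log d .\]

The chain rule gives $\delta_{g^l}\circ g^l\leq\delta_{A_n}\circ B_n+\delta_h\circ b$. Integrate against $\bar\nu_p$, let $p\to\infty$, and sum over the finite places. By Lemma~\ref{lm:different}, \eqref{eq:crit} and Proposition~\ref{prop:bad},
\[l\big(\tfrac12\log d_2-1\big)\leq-l\sum_{v\text{ finite}}L_v\leq d^{-k}H+\log\#\Mon(h)\leq1+Ca_0\log d .\]
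This is impossible when $l/a_0$ is large.
\end{proof}

\section{Places with small Lyapunov exponent}

This section treats the remaining case.

\begin{proposition}\label{prop:second}
There is an integer $m\geq n_0$, with $m=O(n_0)$, such that the following holds. If $H\geq d^m$, $h_{\mathrm{crit}}\leq d^{-m}H$ and $\omega\leq d^{-m}H$, then $S$ is preperiodic.
\end{proposition}

Choose $j=O(n_0)$ so that, by Theorem~\ref{tm:alg}, the bound $\deg S_j\leq d^5$ implies that $S$ is preperiodic. The curve $S_j$ is parametrized by $w=f^{j+1}\circ g$ and $w'=f^j\circ g\circ f$. Let $D\geq d^2$ be their common degree. Put $\eta=D^{-5}$, and let $m\geq n_0$ be minimal with $d^m\geq d^3\eta^{-2}$. We assume the hypotheses of the proposition, and we write $\mu,G,\Phi$ for $\mu_g,G_g,\Phi_g$.

\subsection{Choice of places and coordinates}
Put $\ell_v=\sup\Phi$, so that $0\leq\ell_v\leq2\Lambda_v$. Let $\gamma_v=1$ at archimedean places and $\gamma_v=-\log|d_2!|_v$ at finite places.

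\begin{lemma}\label{lm:places}
There is a finite set $\mathcal P$ of places with $\sum_{v\in\mathcal P}\Lambda_v\geq cH$, such that for $v\in\mathcal P$
\[\ell_v\geq c\Lambda_v>0\quad\text{and}\quad\max(L_v,0)+\gamma_v+\omega_v\leq\eta^2\Lambda_v .\]
\end{lemma}

\begin{proof}
For distinct $a,a'\in\{0,1,\infty\}$ we have $\sum_v\Phi(a,a')=0$, so $\sum_v|\Phi(a,a')|\leq2\sum_v\ell_v$. Solving for $G(0),G(1),G(\infty)$ gives $\sum_v|G(a)|\leq C\sum_v\ell_v+C$.

For any $x$, one of these points $a$ has $\log[x,a]\geq-\epsilon_v$, and then $G(x)\geq-\ell_v-|G(a)|-\epsilon_v$. Also $G\leq-\int G\,d\mu\leq-\min G$. Therefore
\[H\leq2\sum_v\osc G+\omega+1\leq C\sum_v\ell_v+\omega+C .\]
So $\sum_v\ell_v\geq cH$, and the places satisfying the first condition carry a fixed proportion of $H$. By \eqref{eq:crit} and Lemma~\ref{lm:different},
\[\sum_v\big(\max(L_v,0)+\gamma_v+\omega_v\big)\leq h_{\mathrm{crit}}+2\log(d!)+1+\omega\leq\eta^2H/d .\]
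So the places failing the second condition carry at most $H/d$.
\end{proof}

Fix $v\in\mathcal P$ and write $\Lambda=\Lambda_v$. Choose $y_1,y_2\in\P^1(\C_v)$ with $\Phi(y_1,y_2)\geq\ell_v-\eta\Lambda$. Then $\log[y_1,y_2]\geq-2\Lambda$. Let $z$ be a coordinate sending $y_1,y_2$ to $0,\infty$, scaled so that $\int\log|z|\,d\mu=0$. This change of coordinate alters $G$ by $O(\Lambda)$. So Lemma~\ref{lm:holder} holds in the new coordinate with $C\Lambda$ in place of $\Lambda$. We also have $\Phi(z,0)-\Phi(z,\infty)=\log|z|$.

\subsection{Concentration near a segment}

\begin{lemma}\label{lm:axis}
For every $b\in\C_v^*$, we have $\displaystyle\int\log^+\frac{|b|}{|z-b|}\,d\mu(z)\leq C\eta\Lambda$.
\end{lemma}

\begin{proof}
Let $k$ be minimal with $d^{k/2}\geq\eta^{-2}$. Put $A=g^k$, $N=\deg A$, and $R=Cdk\Lambda$ with $C$ large. Then $R/N\leq\eta\Lambda$. Let $t$ be the point of $[-R,R]$ nearest to a median of the $2N-2$ numbers $\log|A(\xi)|$, where $\xi$ runs over the critical points of $A$.

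At a finite place, let $\lambda$ be the Dirac mass at the point of the disc $|z|\leq e^t$. At an archimedean place, let $\lambda$ be the normalized cylindrical area on $\{t\leq\log|z|\leq t+1\}$. Put $\nu=A^*\lambda/N$. We estimate in two ways the integral
\[J=\int\log\Big|\frac{zA'(z)}{A(z)}\Big|\,d\nu(z).\]

\emph{Upper bound.} We use the cross-ratio identity
\begin{equation}\label{eq:cross}
\log|1-y/z|=\Phi(z,y)+\Phi(0,\infty)-\Phi(z,0)-\Phi(y,\infty).
\end{equation}
Put $\varphi(z)=\Phi(z,0)+\Phi(z,\infty)$. By \eqref{eq:cross} and \eqref{eq:derivative}, the integrand of $J$ equals $kL_v+\sum_\xi\Phi(z,\xi)+\varphi(z)-\varphi(Az)$. By \eqref{eq:Phi}, it follows that
\[J\leq kL_v+\frac1N\sum_\xi\int\Phi(z,A\xi)\,d\lambda+\frac{2\ell_v}N-\int\varphi\,d\lambda .\]
Recall that $\Phi(0,\infty)\geq\sup\Phi-\eta\Lambda$. On the support of $\lambda$, \eqref{eq:cross} therefore gives $\Phi(z,y)\leq\Phi(z,0)+C\eta\Lambda$ if $|y|\leq e^t$. Symmetrically, $\Phi(z,y)\leq\Phi(z,\infty)+C\eta\Lambda$ if $|y|\geq e^t$.

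We can use each of these bounds for exactly $N-1$ critical values. This is clear if $t$ is a median. If the median is less than $t=-R$, then at least $N-1$ critical values satisfy the first bound, and the first bound implies the second. The case $t=R$ is symmetric. As $-\int\varphi\,d\lambda\leq CR$, we obtain
\[J\leq kL_v+CR/N+C\eta\Lambda\leq C\eta\Lambda .\]

\emph{Lower bound.} Put
\[\sigma(z)=\log\frac{\max(|z-b|,|b|)}{\max(|z-b|,e^{-R}|b|)}-\big(\big|\log|z|\big|-R\big)^+ .\]
At a finite place, let $\zeta\in\operatorname{supp}\nu$ correspond to a disc of affine radius $r$. The integrand of $J$ at $\zeta$ is $\log(|z|/r)-\delta_A(\zeta)\geq\sigma(\zeta)-k\gamma_v$.

At an archimedean place, $\nu$ has density $|zA'/A|^2/(2\pi N)$ on its support, with respect to cylindrical area. The integral of $e^{2\sigma}$ for this area is at most $CR$. By Jensen's inequality, $2(\int\sigma\,d\nu-J)\leq\log(CR)$. This is at most $\eta\Lambda$, because $\Lambda\geq\eta^{-2}$.

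In both cases $\int\sigma\,d\nu\leq J+\eta\Lambda\leq C\eta\Lambda$. We have $|\Delta\sigma|\leq C$ and $\osc(U_\nu-U_\mu)\leq CR/N$, so $\int\sigma\,d\mu\leq C\eta\Lambda$ by \eqref{eq:transfer}. By Lemma~\ref{lm:holder} at $b$, $0$ and $\infty$, this integral is within $C\eta\Lambda$ of the one in the statement.
\end{proof}

Define the convex function $\psi(t)=\int\max(t,\log|z|)\,d\mu(z)$. Its slopes lie in $[0,1]$. It tends to $0$ at $-\infty$, and $\psi(t)-t$ tends to $0$ at $+\infty$. Lemma~\ref{lm:axis} gives
\begin{equation}\label{eq:radial}
\int\big|\log|z-b|-\log\max(|z|,|b|)\big|\,d\mu(z)\leq C\eta\Lambda\qquad(b\in\C_v).
\end{equation}
So the affine potential $u(b)=\int\log|z-b|\,d\mu(z)$ equals $\psi(\log|b|)+O(\eta\Lambda)$.

Put $s=\psi(0)=\int\log^+|z|\,d\mu=\int\log^+|1/z|\,d\mu$. We have $\Phi(0,\infty)=\int u\,d\mu\leq2s+\epsilon_v$. With Lemma~\ref{lm:holder} for $k=1$, we find $R_0=Cd\Lambda$ such that
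\begin{equation}\label{eq:tails}
c\Lambda\leq s\leq C\Lambda,\qquad\psi(-R_0)\leq s/4,\qquad\psi(R_0)-R_0\leq s/4 .
\end{equation}

\subsection{Newton polygons: proof of Proposition~\ref{prop:second}}
Write $w=P/Q$ with coprime polynomials in $z$. Let $p(t)$ be the mean of $\log|P|$ on $|z|=e^t$; at a finite place, this means its value at the point of the disc $|z|\leq e^t$. Define $q(t)$ similarly. These functions are convex and piecewise affine, with integer slopes in $[0,D]$. Their corners are the logarithms of the moduli of the non-zero roots. Put $\tau=p-q$, and define $\tau'$ in the same way from $w'$. Set $\theta=D\eta\Lambda=D^{-4}\Lambda$.

\begin{lemma}\label{lm:newton}
The functions $\tau$ and $\tau'$ have the same finite number of zeros and change sign at each of them. Corresponding zeros are at distance $O(\theta)$.
\end{lemma}

\begin{proof}
The function $\log|Q|+u\circ w-Du$ has oscillation at most $CD\omega_v$. After rescaling $(P,Q)$, we thus have
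\[\log|Q(z)|+\psi\big(\log|P(z)|-\log|Q(z)|\big)=D\psi(\log|z|)+O(\theta).\]
The left side is $1$-Lipschitz in each of $\log|P|$ and $\log|Q|$. On $|z|=e^t$ we have $\log|P|\leq p(t)+D\epsilon_v$, and likewise for $Q$. Averaging gives
\begin{equation}\label{eq:tropical}
D\psi-q=\psi(\tau)+O(\theta),\qquad D\psi-p=\psi(\tau)-\tau+O(\theta).
\end{equation}
Evaluating at a root of $P$ instead, we get $D\psi-q=O(\theta)$ at each corner of $p$. By \eqref{eq:tropical}, $\tau\leq-s/2$ there. Symmetrically, at each corner of $q$ we have $D\psi-p=O(\theta)$ and $\tau\geq s/2$.

So $p$ and $q$ are affine within distance $s/(2D)$ of a zero of $\tau$. The slope of $\tau$ there is a non-zero integer. Indeed, otherwise $\tau$ would vanish identically and $p=q$ would be affine, contrary to \eqref{eq:tropical}.

The zeros of $\tau$ cut the line into intervals $I_0,\dots,I_r$. On $I_i$ the function $\max(p,q)$ equals an affine function $A_i$. By \eqref{eq:tropical}, the slopes are integers $0=a_0<\dots<a_r=D$, and $A_i\leq D\psi+O(\theta)$ everywhere. In $I_i$, either $\min(p,q)$ has a corner, or $|\tau|$ is unbounded. In both cases $I_i$ contains a point where $|\tau|\geq s/2$ and $D\psi-A_i=O(\theta)$. In particular, the slope $a_i$ determines $A_i$ up to $O(\theta)$.

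We use primes for the data attached to $w'$, and show by induction that $a_i=a_i'$. Suppose that $a_i=a_i'$ and, say, $a_{i+1}<a'_{i+1}$. Let $t$ and $t'$ be the right endpoints of $I_i$ and $I_i'$. At some point of $I_{i+1}$ at distance at least $s/(2D)$ from $t$, we have $A'_{i+1}\leq A_{i+1}+O(\theta)$. Comparing slopes,
\[A'_{i+1}(t)\leq A_{i+1}(t)-\frac s{2D}+O(\theta)=A_i'(t)-\frac s{2D}+O(\theta).\]
Hence $t'\geq t+\varepsilon$, where $\varepsilon=s/(3D^2)$.

The convex function $D\psi-A_i$ equals $s+O(\theta)$ at $t$ and is $O(\theta)$ at some earlier point. So it is at least $s-O(\theta)$ at $t'-\varepsilon$. But $t'-\varepsilon$ lies in $I_i'$, and $|\tau'|\geq\varepsilon$ there. By \eqref{eq:tropical}, \eqref{eq:tails} and the convexity of $\psi$, the value of $D\psi-A_i'$ at this point is at most $s-\varepsilon s/(2R_0)+O(\theta)$. As $\varepsilon s/R_0\geq c\Lambda/(dD^2)$ is much larger than $\theta$, this is a contradiction.

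So the slopes agree, and $A_i=A_i'+O(\theta)$ for all $i$. The zeros of $\tau$ are the points where $A_i=A_{i+1}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
A point where $\tau\geq s/8$ is at distance at least $s/(8D)$ from the zeros of $\tau$. By Lemma~\ref{lm:newton}, there is a sign such that $\tau\geq s/8$ implies $\pm\tau'<0$. With this sign, put
\[\chi(t)=\min\big((t-s/8)^+,R_0\big),\qquad K_v(x,y)=\min\big(\chi(\log|x|),\,\chi(\pm\log|y|)\big).\]
By \eqref{eq:radial}, $\int\big|\log|w|-\tau(\log|z|)\big|\,d\mu=O(\theta)$, and similarly for $w'$. Hence $\int K_v(w,w')\,d\mu=O(\theta)$. The measure $\mu_{S_j}$ is the image of $w^*\mu_f/D$ under $(w,w')$. So \eqref{eq:transfer} gives
\[\int K_v\,d\mu_{S_j}=O(\theta+D\omega_v)=O(\theta).\]
On the other hand, \eqref{eq:tails} gives $\int\chi(\pm\log|z|)\,d\mu\geq s/2$ for both signs. By \eqref{eq:transfer}, the same integrals against $\mu_f$ are at least $s/3$. Since $\min(a,b)\geq ab/R_0$ on $[0,R_0]^2$, we get
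\[\iint K_v\,d\mu_f\,d\mu_f\geq c\Lambda_v/d .\]

We return to the original coordinate. Up to a constant, $K_v(x,\cdot)$ is a difference of two functions of the form $\log\max([\cdot,y_1],e^t[\cdot,y_2])$ with $|t|\leq Cd\Lambda_v$. For $t\leq0$ such a function equals $\log\max([\cdot,y_1],e^t[y_1,y_2])+O(\epsilon_v)$, and the case $t\geq0$ is symmetric. So Lemma~\ref{lm:curves} applies, with $k$ a large absolute constant and $e_v=C\epsilon_v$. By \eqref{eq:close}, the heights $\hh_f$ of the two coordinates on $S_j$ differ by at most $CD\omega$. Summing over $v\in\mathcal P$, we obtain
\[\frac{cH}d\leq C\Big(dk\Big(\frac{D\omega}H+\frac{dk}{\deg S_j}+d^{-k/2}\Big)\Big)^{1/2}H+C .\]
As $H\geq d^m$ and $\omega\leq d^{-m}H$, this forces $\deg S_j\leq d^5$. So $S$ is preperiodic.
\end{proof}

\section{Common preperiodic points}

\subsection{The height gap: proof of Theorem~\ref{tm:gap}}

\begin{theorem}\label{tm:core}
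Assume that $f$ and $g$ are defined over $\bar\Q$ and that $S$ is not preperiodic. Then $\langle f,g\rangle\geq d^{-Cn_0}H$, and at most $d^{Cn_0}$ points satisfy $\hh_f+\hh_g\leq d^{-Cn_0}H$.
\end{theorem}

\begin{proof}
Take $m$ as in Proposition~\ref{prop:second}. The hypotheses on $H$ and $h_{\mathrm{crit}}$ in Propositions~\ref{prop:first} and~\ref{prop:second} cover all cases. So $\omega>d^{-Cm}H$. By \eqref{eq:omega} with a suitable $k=O(n_0)$, we get $\langle f,g\rangle\geq d^{-k_0}H$ for an integer $k_0=O(n_0)$.

Let $E$ be a finite Galois-invariant set on which $\hh_f+\hh_g\leq d^{-2k_0}H$. Apply Lemma~\ref{lm:points} to $f$ and to $g$, with $k=4k_0$. The triangle inequality for the energy gives
\[d^{-k_0}H\leq\langle f,g\rangle\leq C\big(d^{-2k_0}+dk_0/\#E\big)H .\]
Hence $\#E\leq Ck_0d^{k_0+1}$.
\end{proof}

In view of Lemma~\ref{lm:S}, Theorem~\ref{tm:gap} follows once we know that $h(f,g)+1\leq CdH$. The quantity $H$ is unchanged by passing to iterates, so we can check this for the original maps.

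Let $F$ be a lift of $f$. On unit vectors, $\log\|F\|$ has oscillation at most $2d\Lambda_v$. The sum over $v$ of its values above the point $0$ is $h(f(0))\leq d\,\hh_f(0)+H\leq2dH$. By the Cauchy inequalities, the vector of coefficients of $F$ has height at most $CdH$. The same holds for $g$. This proves Theorem~\ref{tm:gap}.

\subsection{Proof of Theorem~\ref{tm:main}}\label{sec:final}
Assume first that one of the maps, say $f$, is not exceptional, and keep the conventions of Section~\ref{sec:conv}. Suppose that $f$ and $g$ share more than $d^{Cn_0}$ preperiodic points, with $C$ as in Theorem~\ref{tm:core}. The maps and a finite set of that many points are defined over the function field of a variety over $\bar\Q$.

Fix $j$ large enough for item (3) of Theorem~\ref{tm:alg} with $N=M^2$. The exceptional maps of a given degree form a constructible set defined over $\Q$. So we can specialize at a $\bar\Q$-point in such a way that $f$ stays non-exceptional, the degrees of $f$, $g$ and $S_j$ are unchanged, and the chosen points stay distinct.

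By Theorem~\ref{tm:core}, the curve $S$ attached to the specialized pair is preperiodic. Its periodic images have degree at most $M^2$. By Lemma~\ref{lm:gap}, so does its $j$-th image. Thus $\deg S_j\leq M^2$ for the original pair as well. Theorem~\ref{tm:alg} shows that $S$ is preperiodic, and Lemma~\ref{lm:S} gives $\Preper(f)=\Preper(g)$.

Finally, assume that both maps are exceptional. An exceptional map has the same preperiodic points as a map of degree $4$: a conjugate of $z^4$ or of the fourth Chebyshev polynomial, or the Latt\`es map induced by multiplication by $2$ on the same quotient of the same elliptic curve. By \cite[Theorem~1.3]{JY}, two maps of degree $4$ with different preperiodic sets share at most $B(4)$ preperiodic points. This is an absolute constant, and the proof is complete.

\begin{thebibliography}{DKY2}

\bibitem[AD]{AD} F.~Amoroso and S.~David. Minoration de la hauteur normalis\'ee des hypersurfaces. \emph{Acta Arith.}, 92:339--366, 2000.

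\bibitem[BD]{BD} J.-Y.~Briend and J.~Duval. Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbb{CP}^k$. \emph{Acta Math.}, 182:143--157, 1999.

\bibitem[BR]{BR} M.~Baker and R.~Rumely. \emph{Potential theory and dynamics on the Berkovich projective line}. Amer. Math. Soc., 2010.

\bibitem[DH]{DH} A.~Douady and J.~H.~Hubbard. A proof of Thurston's topological characterization of rational functions. \emph{Acta Math.}, 171:263--297, 1993.

\bibitem[DKY1]{DKY1} L.~DeMarco, H.~Krieger, and H.~Ye. Uniform Manin--Mumford for a family of genus 2 curves. \emph{Ann. of Math. (2)}, 191:949--1001, 2020.

\bibitem[DKY2]{DKY2} L.~DeMarco, H.~Krieger, and H.~Ye. Common preperiodic points for quadratic polynomials. \emph{J. Mod. Dyn.}, 18:363--413, 2022.

\bibitem[DM1]{DM1} L.~DeMarco and N.~M.~Mavraki. Dynamics on $\P^1$: preperiodic points and pairwise stability. \emph{Compos. Math.}, 160:356--387, 2024.

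\bibitem[DM2]{DM2} L.~DeMarco and N.~M.~Mavraki. Dynamical relations on $\P^1$, higher bifurcations, and arithmetic bigness. Preprint, arXiv:2610.40147, 2026.

\bibitem[DoH]{DoH} J.~R.~Doyle and T.~Hyde. Polynomials with many rational preperiodic points. arXiv:2201.11707, 2022.

\bibitem[FRL1]{FRL1} C.~Favre and J.~Rivera-Letelier. \'Equidistribution quantitative des points de petite hauteur sur la droite projective. \emph{Math. Ann.}, 335:311--361, 2006.

\bibitem[FRL2]{FRL2} C.~Favre and J.~Rivera-Letelier. Rigidit\'e, expansion et entropie en dynamique non-archim\'edienne. Preprint, 2025.

\bibitem[G]{G} T.~Gauthier. H\"older estimates and uniformity in arithmetic dynamics. Preprint, 2024.

\bibitem[GY]{GY} C.~Gong and J.~W.~Yap. Non-Archimedean rigidity and uniformity for common preperiodic points. Preprint, arXiv:2607.19252, 2026.

\bibitem[JY]{JY} Z.~Ji and J.~W.~Yap. Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\P^1)^n$. Preprint, arXiv:2610.40152, 2026.

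\bibitem[Le]{Le} G.~Levin. Symmetries on Julia sets. \emph{Math. Notes}, 48:1126--1131, 1990.

\bibitem[Mo]{Mo} A.~Moriwaki. Arithmetic height functions over finitely generated fields. \emph{Invent. Math.}, 140:101--142, 2000.

\bibitem[MS]{MS} N.~M.~Mavraki and H.~Schmidt. On the dynamical Bogomolov conjecture for families of split rational maps. \emph{Duke Math. J.}, 174, 2025.

\bibitem[O]{O} J.~E.~Olson. On the sum of two sets in a group. \emph{J. Number Theory}, 18:110--120, 1984.

\bibitem[Pa]{Pa} F.~Pakovich. On algebraic curves $A(x)-B(y)=0$ of genus zero. \emph{Math. Z.}, 288:299--310, 2018.

\bibitem[Po]{Po} J.~Poineau. Dynamique analytique sur $\mathbf Z$. II : \'Ecart uniforme entre Latt\`es et conjecture de Bogomolov--Fu--Tschinkel. arXiv:2207.01574, 2022.

\bibitem[ZM]{ZM} M.~E.~Zieve and P.~M\"uller. On Ritt's polynomial decomposition theorems. Preprint, arXiv:0807.3578, 2008.

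\end{thebibliography}
\end{document}
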